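# Random integer polynomials of large degree have Galois group $S_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial of degree $n$ whose coefficients are independent samples from a fixed non-degenerate law on $\mathbb Z$ of finite variance, with the first and last conditioned to be nonzero. We prove unconditionally that, with probability $1-O(1/\log n)$, the polynomial $f$ is irreducible, its discriminant is not a square, and its Galois group is $S_n$. This includes coefficients in $\{-1,1\}$ and in $\{0,1\}$. The main tool is a counting theorem: the number of integer polynomials of degree at most $d$ and Mahler measure at most $T$ is $e^{o(d)}$ if and only if $T=o(\sqrt d)$.

## 1. Introduction

Choose the coefficients of a polynomial $f$ of degree $n$ independently from a fixed non-degenerate law on $\mathbb Z$, with nonzero leading and constant terms. The central conjecture about this model has two parts. With probability tending to one as $n\to\infty$, the polynomial should be irreducible, and its Galois group should be $S_n$. The first part goes back to Odlyzko and Poonen [OP] for $0/1$ coefficients. The second was conjectured by Bary-Soroker and Kozma [BK, §4], and it requires showing that the discriminant is not a square.

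Motivated by this conjecture, Michelen and Yakir [MY] proved a law of large numbers for the logarithm of the discriminant. They also showed that, for normalized sub-Gaussian coefficients, the Mahler measure of $f$ is typically $(e^{-\gamma/2}+o(1))\sqrt n$. We show that no exponentially large family of integer polynomials has Mahler measure of smaller order, and we use this to prove the conjecture.

### Previous results

On irreducibility and containment of $A_n$, the following was known.

- Konyagin [Kon] showed that a random $0/1$ polynomial is irreducible with probability $\gg1/\log n$.
- Breuillard and Varjú [BV] proved irreducibility and containment of $A_n$ for every non-degenerate finitely supported law, assuming the Riemann hypothesis for Dedekind zeta functions (GRH).
- Bary-Soroker and Kozma [BK] proved the same conclusions unconditionally for the uniform law on $\{1,\dots,L\}$ when $L$ has at least four distinct prime factors. Bary-Soroker, Koukoulopoulos and Kozma [BKK] did so for a class of laws that includes the uniform law on any $35$ or more consecutive integers. For general finitely supported laws they excluded factors of degree at most $\theta n$, for some $\theta>0$.
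- For $\pm1$ coefficients, Bary-Soroker, Hokken, Kozma and Poonen [BHKP] proved irreducibility along special sequences of degrees.
- Kogler [Kog] recently proved irreducibility for uniform $0/1$ coefficients unconditionally. His key estimate is specific to that law.

On distinguishing $S_n$ from $A_n$, Bary-Soroker and Goldgraber [BG] obtained $S_n$ when the range of the coefficients tends to infinity. For a fixed finitely supported law $\mu$, Blachar, Breuillard and Kozma [BBK] recently proved that the discriminant is a square with probability $O(1/\log n)$, provided $\sum_b\mu(b)^2<e^{-12}$. This gives $S_n$ for the uniform law on more than $e^{12}$ consecutive integers.

### New results

Fix $H\ge1$ and $0<\rho<1$. Throughout, $f=\sum_{j=0}^n a_jx^j$, where the $a_j$ are independent integer-valued random variables such that
$$
a_0a_n\ne0\ \text{ a.s.},\qquad \mathbb E a_j^2\le H^2\ \ (0\le j\le n),\qquad \max_{b}\mathbb P(a_j=b)\le\rho\ \ (0<j<n). \tag{1}
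$$
This covers every fixed non-degenerate law of finite variance, in both the monic and the non-monic model.

**Theorem 1.** *With probability $1-O_{H,\rho}(1/\log n)$, the polynomial $f$ is irreducible over $\mathbb Q$, its Galois group is $S_n$, and some prime divides $\operatorname{disc}f$ exactly once.*

For $\pm1$ coefficients, irreducibility along all degrees was previously known only under GRH. For both $\pm1$ and $0/1$ coefficients, the other two conclusions were open even under GRH. We do not expect the error term to be optimal. For irreducibility with bounded coefficients we prove sharper estimates, which Kogler [Kog] obtained in the $0/1$ case.

**Theorem 2.** *Suppose in addition that $|a_j|\le H$ almost surely for all $j$.*

*(a) For some $c=c(H,\rho)>0$, with probability $1-O(\exp(-cn/\log^4n))$, the polynomial $f$ is a product of cyclotomic polynomials and a single polynomial irreducible over $\mathbb Q$.*

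*(b) $\mathbb P(f\text{ is reducible over }\mathbb Q)=\mathbb P(f(1)f(-1)=0)+O(1/n)$.*

*In particular, a uniformly random $\pm1$ polynomial is reducible with probability $\sqrt{8/(\pi n)}+O(1/n)$ for odd $n$, and $O(1/n)$ for even $n$.*

Write $e(\theta)=e^{2\pi i\theta}$. The Mahler measure of $g=a\prod(x-\alpha_i)$ is
$$
M(g)=|a|\prod_i\max(1,|\alpha_i|)=\exp\int_0^1\log|g(e(\theta))|\,d\theta .
$$
It is multiplicative, it is at least $1$ for nonzero $g\in\mathbb Z[x]$, and it is at most the Euclidean norm $\|g\|_2$ of the coefficient vector. Let $\mathcal N(d,T)$ be the number of nonzero $g\in\mathbb Z[x]$ with $\deg g\le d$ and $M(g)\le T$.

**Theorem 3.** *There is an absolute constant $C_0$ such that, for $1\le T<\sqrt d$,*
$$
\mathcal N(d,T)\le\exp\left(\frac{C_0\,d}{\log(\sqrt d/T)}\right).
$$

The previous bound, due to Dubickas and Konyagin [DK], is $T^{(1+o(1))d}$ for $T\ge2$. It is exponential in $d$ even for fixed $T$. Dubickas [Dub] obtained a subexponential bound for polynomials whose measure equals a given integer below $d^{1/2-\varepsilon}$.

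The threshold $\sqrt d$ is sharp. The $0/1$ polynomials with at most $\varepsilon^2d$ nonzero terms have measure at most $\varepsilon\sqrt d$, and there are exponentially many of them. Hence $\mathcal N(d,T)=e^{o(d)}$ if and only if $T=o(\sqrt d)$.

### Outline

A fixed polynomial of degree $d$ divides $f$ with probability exponentially small in $d$. By Theorem 3 and a union bound, with high probability every divisor of $f$ of large degree $d$ has measure $\gg\sqrt d$. Since $M(f)$ has order at most $\sqrt n$, the polynomial $f$ cannot be a product of two such divisors. A version of Theorem 3 over number fields excludes large blocks of imprimitivity. Small factors and small blocks are excluded by reduction modulo primes.

It remains to find a transposition. As in [BBK], we look for a prime $p$ modulo which $f$ has one double root and no other repeated factor. The obstacle identified there is the possibility of repeated factors of large degree. We remove it for $p\le n^{1/24}$ with a device of Poonen [Poo]: modulo $p$, the derivative $f'$ does not depend on $a_p,a_{2p},\dots$. See also [Baz] for squarefree polynomials with restricted coefficients over finite fields.

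In §2 all constants are absolute. From §3 on, they may depend on $H$ and $\rho$, and $n$ is assumed sufficiently large. Divisors of $f$ are taken in $\mathbb Z[x]$.

## 2. Counting polynomials of small Mahler measure

We first majorize $|g|/M(g)$ on the unit circle by a function from a small family. The proof is a direct form of an entropy bound for Sobolev classes, in the spirit of Birman and Solomjak [BS].

**Lemma 4.** *Let $d\ge1$ and $N\ge3$ be integers. There is a family $\mathcal V$ of at most $2^{170N}$ bounded measurable functions $v:\mathbb R/\mathbb Z\to\mathbb R$, each with $\int v\le84d/N$, with the following property. For every nonzero $g\in\mathbb C[x]$ of degree at most $d$, some $v\in\mathcal V$ satisfies*
$$
|g(e(\theta))|\le M(g)e^{v(\theta)}\quad\text{for all }\theta. \tag{2}
$$

*Proof.* Put $\tau=d/N$ and $r=1-1/N$. For each root $\alpha_i$ of $g$, let $\beta_i=\overline{\alpha_i}$ if $|\alpha_i|\le1$, and $\beta_i=1/\alpha_i$ otherwise. Then $|\beta_i|\le1$ and $|g(e(\theta))|=M(g)\prod_i|1-\beta_ie(\theta)|$. Define
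$$
u(\theta)=\sum_i\log|1-r\beta_ie(\theta)|.
$$
The identity $|1-rw|^2-r|1-w|^2=(1-r)(1-r|w|^2)$ gives $|1-w|\le r^{-1/2}|1-rw|$ for $|w|\le1$. Since $\log(1/r)\le2/N$, we obtain
$$
|g(e(\theta))|\le M(g)e^{u(\theta)+\tau}. \tag{3}
$$
The function $u$ is smooth and has mean zero. Differentiating twice and using Parseval's identity,
$$
\int|u''|\le4\pi^2\sum_i\int_0^1\frac{d\theta}{|1-r\beta_ie(\theta)|^2}=\sum_i\frac{4\pi^2}{1-r^2|\beta_i|^2}\le40dN.
$$

For $j\in\mathbb Z/N\mathbb Z$, let $J_j=[j/N,(j+1)/N)$, and put
$$
\gamma_j=\frac1N\int_{J_j}|u''|,\qquad A_j=\lceil u(j/N)/\tau\rceil,\qquad B_j=\lceil\gamma_j/\tau\rceil .
$$
Then $\sum\gamma_j\le40N\tau$ and $\sum B_j\le41N$. By Rolle's theorem, $u$ differs on $J_j$ by at most $\gamma_j$ from its linear interpolant at the endpoints. Let $\ell$ be the continuous function that is linear on each $J_j$ and has $\ell(j/N)=\tau A_j$. Then
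$$
-\tau B_j\le\ell-u\le\tau+\tau B_j\quad\text{on }J_j. \tag{4}
$$
Define $v=\ell+\tau(B_j+1)$ on $J_j$. By (4), $u+\tau\le v\le u+2\tau+2\tau B_j$ on $J_j$. Hence (2) follows from (3), and $\int v\le84\tau$.

It remains to count the functions $v$ that arise. We have
$$
\left|u\left(\tfrac{j+1}N\right)-2u\left(\tfrac jN\right)+u\left(\tfrac{j-1}N\right)\right|\le\gamma_{j-1}+\gamma_j,
$$
so $\sum_j|A_{j+1}-2A_j+A_{j-1}|\le82N$. Since $\int\ell=(\tau/N)\sum A_j$, integrating (4) gives $|\sum A_j|\le42N$.

A periodic sequence is determined by its second differences and its sum. So $v$ is determined by the vector consisting of the $B_j$, the second differences of the $A_j$, and $\sum A_j$. This vector lies in $\mathbb Z^{2N+1}$ and has $\ell^1$ norm at most $165N$. Since $\sum_{b\in\mathbb Z}2^{-|b|}=3$, there are at most $2^{165N}3^{2N+1}\le2^{170N}$ such vectors. ∎

Theorem 3 is the case $L=\mathbb Q$ of the next result. Its proof combines Szegő's lower bound for the norms of monic orthogonal polynomials with a Gaussian-weight count of lattice points, as in [MO].

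**Theorem 5.** *Let $L$ be a number field of degree $k$, and let $\sigma$ range over its $k$ embeddings in $\mathbb C$. Let $T_\sigma>0$, and suppose that $T=(\prod_\sigma T_\sigma)^{1/k}$ satisfies $1\le T<\sqrt d$. Then the number of nonzero $g\in\mathcal O_L[x]$ with $\deg g\le d$ and $M(g^\sigma)\le T_\sigma$ for all $\sigma$ is at most*
$$
\exp\left(\frac{C_0\,kd}{\log(\sqrt d/T)}\right),
$$
*where $C_0$ is absolute.*

*Proof.* Put $\lambda=\log(\sqrt d/T)$, so that $0<\lambda\le d$. Apply Lemma 4 with $N=\lceil168d/\lambda\rceil\le169d/\lambda$. Every $v\in\mathcal V$ then has $\int v\le\lambda/2$, and there are $\exp(O(kd/\lambda))$ tuples $(v_\sigma)\in\mathcal V^k$. Fix one tuple. It suffices to prove a bound $\exp(O(kd/\lambda))$ for the number of $g$ in the statement such that $(g^\sigma,v_\sigma)$ satisfies (2) for every $\sigma$.

For each $\sigma$, give $\mathbb C[x]$ the inner product with norm
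$$
\|P\|_\sigma^2=\int_0^1|P(e(\theta))|^2e^{-2v_\sigma(\theta)}\,d\theta.
$$
Let $\phi_{\sigma,j}$ be the monic orthogonal polynomial of degree $j$. By Jensen's inequality,
$$
\|\phi_{\sigma,j}\|_\sigma^2\ge M(\phi_{\sigma,j})^2e^{-2\int v_\sigma}\ge e^{-\lambda}.
$$
For any $g=\sum_{j\le d}b_jx^j\in\mathcal O_L[x]$, write $g^\sigma=\sum_jc_{j,\sigma}\phi_{\sigma,j}$ and $c_j=(c_{j,\sigma})_\sigma\in\mathbb C^k$. Since the $\phi_{\sigma,j}$ are monic,
$$
c_j=(\sigma b_j)_\sigma+(\text{a vector depending only on }b_{j+1},\dots,b_d). \tag{5}
$$

Give $\mathbb C^k$ the Euclidean norm $|y|^2=k^{-1}\sum_\sigma(T/T_\sigma)^2|y_\sigma|^2$. The polynomials being counted satisfy $\|g^\sigma\|_\sigma\le T_\sigma$ by (2). Thus $\sum_j|c_{j,\sigma}|^2\le e^\lambda T_\sigma^2$, and so
$$
\sum_{j=0}^d|c_j|^2\le e^\lambda T^2=de^{-\lambda}. \tag{6}
$$

For nonzero $b\in\mathcal O_L$, the inequality of arithmetic and geometric means gives $|(\sigma b)_\sigma|^2\ge|\operatorname{Norm}(b)|^{2/k}\ge1$. Hence any translate $\Lambda$ of the image of $\mathcal O_L$ in $\mathbb C^k$ is $1$-separated. It has at most one point of norm less than $1/2$. By comparing volumes, it has at most $(i+2)^{2k}$ points of norm less than $(i+1)/2$. With $s=(4\lambda+12)k$, it follows that
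$$
\sum_{y\in\Lambda}e^{-s|y|^2}\le1+\sum_{i\ge1}\left((i+2)^2e^{-(\lambda+3)i^2}\right)^k\le1+e^{-\lambda},
$$
because $\sum_{i\ge1}(i+2)^2e^{-3i^2}<1$. Using (5), and summing first over $b_0$, then over $b_1$, and so on, we get
$$
\sum_{b_0,\dots,b_d\in\mathcal O_L}\exp\Big(-s\sum_j|c_j|^2\Big)\le(1+e^{-\lambda})^{d+1}.
$$
The number of $g$ satisfying (6) is therefore at most
$$
\exp\big(sde^{-\lambda}+(d+1)e^{-\lambda}\big)\le\exp\big((4\lambda+14)e^{-\lambda}kd\big)=\exp(O(kd/\lambda)).\qquad∎
$$

## 3. Divisors of large degree

Fix $\varepsilon=\varepsilon(\rho)\in(0,1)$ such that $C_0/\log(1/\varepsilon)\le\frac12\log(1/\rho)$.

**Lemma 6.** *Let $D\ge1$. With probability $1-O(\rho^{D/2})$, every divisor $g$ of $f$ of degree at least $D$ satisfies $M(g)>\varepsilon\sqrt{\deg g}$. On this event, if $f$ is a product of two divisors of degree at least $D$, then*
$$
M(f)>\varepsilon^2\sqrt{Dn/2}. \tag{7}
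$$

*Proof.* Fix $g$ of degree $d$, where $1\le d\le n$. Given the other coefficients, at most one choice of $(a_1,\dots,a_{d-1})$ makes $g$ divide $f$. Indeed, the polynomials given by two such choices would differ by a nonzero multiple of $g$ of degree less than $d$. Hence $\mathbb P(g\mid f)\le\rho^{d-1}$.

By Theorem 3, at most $\rho^{-d/2}$ integer polynomials of degree $d$ have measure at most $\varepsilon\sqrt d$. (There are none if $\varepsilon\sqrt d<1$.) Summing over $d\ge D$ proves the first assertion. The second follows from multiplicativity, since one of the two factors has degree at least $n/2$. ∎

## 4. Congruences and irreducibility

We use the parameters
$$
z=n^{1/24},\qquad t=\lceil\log^2n\rceil,\qquad m=\lceil\log^6n\rceil,\qquad\eta=\exp(-n^{1/4}).
$$
By Markov's inequality and $M(f)\le\|f\|_2$, with probability $1-O(1/\log^2n)$ we have
$$
|a_0|,|a_n|\le\log n,\qquad M(f)\le\sqrt n\log n. \tag{8}
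$$

Choose a positive integer $W$ with $H^2/W^2\le(1-\rho)/2$. For $0<j<n$, the law of $a_j$ gives mass at least $(1+\rho)/2$ to $[-W,W]$. Its two most likely values in this interval, say $b_j\neq b_j'$, therefore each have probability at least $\kappa=(1-\rho)/(4W)$. Let $p_0$ be the least prime exceeding $2W$. No prime $p\ge p_0$ divides $b_j-b_j'$. In particular,
$$
\max_b\mathbb P(a_j\equiv b\bmod p)\le1-\kappa\qquad(p\ge p_0,\ 0<j<n). \tag{9}
$$

For a prime $p\ge p_0$, call an ideal $I\subseteq\mathbb Z[x]$ a *$p$-ideal* if it contains both $p^2$ and a monic polynomial of degree at most $n^{1/8}$ whose constant term is prime to $p$. The unit ideal is allowed. Put $\delta(I)=1/[\mathbb Z[x]:I]$. For example, if $F\in\mathbb F_p[x]$ is monic, $F(0)\neq0$ and $\deg F\le n^{1/8}$, then $(p,F)$ is a $p$-ideal with $\delta=p^{-\deg F}$.

**Lemma 7.** *Let $p_1,\dots,p_s\ge p_0$ be distinct primes with product at most $n^{1/8}$, and let $I_i$ be a $p_i$-ideal. Then*
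$$
\Big|\mathbb P(f\in I_1\cap\dots\cap I_s)-\prod_i\delta(I_i)\Big|\le\eta.
$$
*The same holds conditionally on $a_0$ and $a_n$.*

*Proof.* Let $R=\prod_i\mathbb Z[x]/I_i$, let $Q=\prod_i p_i^2\le n^{1/4}$, and let $d=\lfloor n^{1/8}\rfloor$. In each factor of $R$, the element $x$ is a unit and $1,x,\dots,x^{d-1}$ generate the additive group. Hence any $d$ consecutive powers of $x$ generate each factor additively. The factors have coprime orders, so these powers generate $R$.

Let $\chi$ be a nontrivial additive character of $R$. For at least $\lfloor(n-1)/d\rfloor$ indices $0<j<n$, the number $\zeta=\chi(x^j)$ is a $Q$th root of unity other than $1$. For such $j$ we also have $\zeta^{b_j-b_j'}\ne1$, so
$$
|\mathbb E\zeta^{a_j}|\le1-2\kappa+2\kappa\cos(\pi/Q)\le1-4\kappa/Q^2.
$$
By independence, $|\mathbb E(\chi(f)\mid a_0,a_n)|\le\exp(-\kappa n^{3/8})\le\eta$. Fourier inversion on $R$ finishes the proof. ∎

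**Lemma 8.** *With probability $1-O(1/\log^2n)$, the following holds for both $s=0$ and $s=1$. There is a prime $p\nmid a_n$ such that $f\equiv Fw\pmod p$, where $\deg F=s$ and $w\in\mathbb F_p[x]$ has no irreducible factor of degree at most $m$.*

*Proof.* Let $\mathcal P$ be the set of primes in $(z/2,z]$. For $p\in\mathcal P$, let $\mathcal I_p$ be the set of monic irreducible polynomials $\psi\ne x$ in $\mathbb F_p[x]$ of degree at most $m$. There are at most $p^d/d$ monic irreducibles of degree $d$, so $\sum_{\psi\in\mathcal I_p}p^{-\deg\psi}\le1+\log m$. Therefore
$$
\nu_p:=\prod_{\psi\in\mathcal I_p}(1-p^{-\deg\psi})\gg m^{-2}.
$$

Fix $s\in\{0,1\}$. For monic $F\in\mathbb F_p[x]$ of degree $s$ with $F(0)\ne0$, let $E(p,F)$ be the event that $f\bmod p$ is divisible by $F$ but not by $F\psi$ for any $\psi\in\mathcal I_p$. We claim that, for distinct $p,q\in\mathcal P$,
$$
\begin{aligned}
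\mathbb P(E(p,F))&=p^{-s}\nu_p+O(n^{-2}),\\
\mathbb P(E(p,F)\cap E(q,\tilde F))&=(pq)^{-s}\nu_p\nu_q+O(n^{-2}).
\end{aligned}\tag{10}
$$

We prove the second estimate; the first is the same argument with one prime. Apply inclusion–exclusion over $\mathcal I_p\sqcup\mathcal I_q$. By the Bonferroni inequalities, the probability lies between the truncations at orders $t-1$ and $t$. Each term prescribes a divisor of $f\bmod p$ and a divisor of $f\bmod q$, both of degree at most $1+tm\le n^{1/8}$. So Lemma 7 applies to each term. There are $\exp(O(\log^9n))$ terms, and their errors total $O(n^{-2})$.

The main terms are the corresponding truncations of the expansion of $(pq)^{-s}\nu_p\nu_q$. These two truncations enclose that product and differ by at most $(2+2\log m)^t/t!=O(n^{-2})$. This proves (10).

Let $E_p=\bigcup_FE(p,F)$. This is a disjoint union of one event if $s=0$, and of $p-1$ events if $s=1$. By (10), $\mathbb P(E_p)\gg m^{-2}$, and the indicators of distinct $E_p$ have covariance $O(1/n)$. By Chebyshev's inequality, the probability that no $E_p$ occurs is
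$$
\ll m^2/|\mathcal P|+m^4/n\ll n^{-1/25}.
$$
Finally, on the event (8), no $p\in\mathcal P$ divides $a_0a_n$. In particular, $x$ does not divide $f\bmod p$. ∎

**Proposition 9.** *With probability $1-O(1/\log^2n)$, the polynomial $f$ is irreducible over $\mathbb Q$.*

*Proof.* Assume (8), the conclusion of Lemma 8, and the conclusion of Lemma 6 with $D=m$. The case $s=0$ of Lemma 8 shows that $f$ has no divisor of degree between $1$ and $m$. If $f$ were reducible, (7) would then give $M(f)\gg\sqrt n\log^3n$, contrary to (8). ∎

## 5. Primitivity

We use two bounds for the number of isomorphism classes of number fields of degree $k$ and absolute discriminant at most $X$. Schmidt [Sch] proved that this number is $O_k(X^{(k+2)/4})$. Couveignes [Cou, Theorem 2] proved that it is at most $k^{Ck\log^3k}X^{C\log^3k}$ for $k\ge C$, where $C$ is absolute. We also use Mahler's inequality $|\operatorname{disc}P|\le n^nM(P)^{2n-2}$ for $P$ of degree $n$ [Mah].

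**Lemma 10.** *Consider the polynomials $P\in\mathbb Z[x]$ of degree $n$ that are irreducible over $\mathbb Q$, have leading coefficient $a$ with $|a|\le\log n$, and satisfy $M(P)\le\sqrt n\log n$. At most $\exp(O(n/\log\log n))$ of them have a Galois group that preserves a partition of the roots into blocks of size $d$, for some $m\le d<n$.*

*Proof.* Fix $d$ and put $k=n/d$, so that $2\le k\le n/\log^6n$. Let $\alpha$ be a root of such a polynomial $P$. The field $K=\mathbb Q(\alpha)$ has a subfield $L$ of degree $k$, namely the fixed field of the stabilizer of the block containing $\alpha$. Let $g$ be $a$ times the monic minimal polynomial of $\alpha$ over $L$. Then $\deg g=d$ and
$$
\prod_{\sigma:L\to\mathbb C}g^\sigma=a^{k-1}P. \tag{11}
$$
Thus $(L,g)$ determines $P$, and it suffices to count these pairs up to isomorphism.

By Gauss's lemma at each finite place of the splitting field, the quotient of $P$ by any monic factor has algebraic integer coefficients. In particular, $g\in\mathcal O_L[x]$.

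*The field $L$.* For the same reason, the coefficient $\omega_i$ of $x^{n-1-i}$ in $P(x)/(x-\alpha)$ lies in $\mathcal O_K$. It is an integer polynomial in $\alpha$ with leading term $a\alpha^i$. Hence $1,\omega_1,\dots,\omega_{n-1}$ span a sublattice of $\mathcal O_K$ with discriminant $\operatorname{disc}P$. By the discriminant formula for a tower and Mahler's inequality,
$$
|\operatorname{disc}L|^d\le|\operatorname{disc}K|\le|\operatorname{disc}P|\le n^{3n}.
$$
So $|\operatorname{disc}L|\le n^{3k}$. The bounds of Schmidt and Couveignes leave at most $\exp(O(k\log^4n))\le\exp(O(n/\log^2n))$ choices for $L$.

*The polynomial $g$.* We have $1\le M(g^\sigma)\le M(P)\le n$ for every $\sigma$. Put $T_\sigma=\lceil M(g^\sigma)\rceil$. There are at most $n^k\le\exp(n/\log^5n)$ choices for $(T_\sigma)$. By (11), their geometric mean satisfies
$$
1\le T\le2\big(|a|^{k-1}M(P)\big)^{1/k}\le2n^{1/(2k)}\log n.
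$$
If $k\le\log n$, then $\sqrt d\ge\sqrt{n/\log n}$ and $T\le2n^{1/4}\log n$. If $k>\log n$, then $\sqrt d\ge\log^3n$ and $T\le4\log n$. In both cases $\sqrt d/T\ge\log n$. For each choice of $L$ and $(T_\sigma)$, Theorem 5 therefore leaves at most $\exp(C_0n/\log\log n)$ choices for $g$.

Multiplying these bounds and summing over $d$ proves the lemma. ∎

**Proposition 11.** *With probability $1-O(1/\log^2n)$, the polynomial $f$ is irreducible and its Galois group is primitive.*

*Proof.* We may assume that $f$ is irreducible and satisfies (8) and the conclusion of Lemma 8. Each value of $f$ has probability at most $\rho^{n-1}$. By Lemma 10, a system of blocks of size $d$ with $m\le d<n$ therefore occurs with exponentially small probability.

Suppose that there is a system of blocks of size $d$ with $2\le d\le m$. Take the prime $p$ and the factorization $f\equiv Fw\pmod p$ given by Lemma 8 with $s=1$. View the roots of $f$ in $\overline{\mathbb Q}_p$. They are integral, since $p\nmid a_n$. By Hensel's lemma, the root of $F$ lifts to a root $\alpha\in\mathbb Z_p$ of $f$.

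The group $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ fixes $\alpha$, so it preserves the block containing $\alpha$. The other $d-1$ roots in this block therefore define a monic factor of $f/(x-\alpha)$ in $\mathbb Z_p[x]$. Its reduction is a factor of $w$ of degree between $1$ and $m$, a contradiction. ∎

## 6. A transposition

We first exclude repeated factors of large degree.

**Lemma 12.** *With probability $1-O(1/n)$, there is no prime $p\in[p_0,z]$ for which $f\bmod p$ is divisible by the square of an irreducible polynomial of degree greater than $t$.*

*Proof.* Fix $p$ and write $\bar f=f\bmod p$. At least $t$ indices $0<j<n$ are prime to $p$, so (9) gives $\mathbb P(\bar f'=0)\le(1-\kappa)^t$.

Note that $tp<n$. Condition on all coefficients except $a_p,a_{2p},\dots,a_{tp}$. This determines $\bar f'$. If $\bar f'\neq0$, then every repeated irreducible factor of $\bar f$ is one of the at most $n$ irreducible factors of $\bar f'$.

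Fix such a factor $\psi$ of degree greater than $t$, and a root $\alpha$ of $\psi$. The element $\alpha^p$ is conjugate to $\alpha$, so $\alpha^p,\alpha^{2p},\dots,\alpha^{tp}$ are linearly independent over $\mathbb F_p$. The equation $\bar f(\alpha)=0$ therefore determines $a_p,\dots,a_{tp}$ modulo $p$. By (9), it holds with probability at most $(1-\kappa)^t$.

The total probability, over all $p$, is at most $z(n+1)(1-\kappa)^t=O(1/n)$. ∎

For a prime $q$, let $X_q$ be the number of $b\in\mathbb F_q^\times$ such that $(x-b)^2$ divides $f\bmod q$. Let $\mathcal A_p$ be the event that $X_q=0$ for all primes $q$ with $p<q\le z$. The next lemma is an instance of Selberg's sieve.

**Lemma 13.** *Let $p\in[p_0,z]$ be prime, and let $I$ be a $p$-ideal. Then*
$$
\mathbb P(\{f\in I\}\cap\mathcal A_p)\ll\delta(I)\frac{\log p}{\log n}+n\eta.
$$
*The same holds conditionally on $a_0$ and $a_n$.*

*Proof.* Let $\mathcal R$ be the set of squarefree positive integers $r\le z$ with no prime factor at most $p$. Define
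$$
Y_q=\frac1{q+1}-\frac{q^2}{q^2-1}X_q,\qquad S=\sum_{r\in\mathcal R}\prod_{q\mid r}Y_q,\qquad G=\sum_{r\in\mathcal R}\prod_{q\mid r}\frac1{q+1}.
$$
On $\mathcal A_p$ we have $S=G\ge1$. So the probability in question is at most $G^{-2}\,\mathbb E(\mathbf 1_{f\in I}S^2)$.

Compare with a model in which the event $f\in I$ and all the events $(x-b)^2\mid f\bmod q$ are independent, with probabilities $\delta(I)$ and $q^{-2}$. In that model, $X_q$ is binomial with parameters $q-1$ and $q^{-2}$. Thus $Y_q$ has mean $0$ and variance $1/(q+1)$, and $\mathbf 1_{f\in I}S^2$ has mean $\delta(I)G$.

Now expand $\mathbf 1_{f\in I}S^2$ as a linear combination of indicators of intersections of these events. The absolute values of the coefficients in $Y_q$ sum to $(q^2+1)/(q+1)\le q$, so those in $S^2$ sum to at most $z^4\le n$. Each intersection involves primes with product at most $z^3=n^{1/8}$, and at most two values of $b$ for each $q$. By Lemma 7, its probability is within $\eta$ of its value in the model. Hence
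$$
\mathbb P(\{f\in I\}\cap\mathcal A_p)\le\delta(I)/G+n\eta.
$$

Finally, let $\sigma_1(r)$ denote the sum of the divisors of $r$. Then
$$
G\prod_{q\le p}\Big(1+\frac1{q+1}\Big)\ge\sum_{\substack{r\le z\\ r\text{ squarefree}}}\frac1{\sigma_1(r)}\gg\log z.
$$
The last bound follows by Cauchy–Schwarz from $\sum_{r\le z,\ r\text{ squarefree}}1/r\gg\log z$ and $\sum_{r\le z}\sigma_1(r)/r^2\ll\log z$. Mertens' theorem now gives $G\gg\log n/\log p$. ∎

**Proposition 14.** *With probability $1-O(1/\log n)$, some prime divides $\operatorname{disc}f$ exactly once, and the Galois group of $f$ contains a transposition.*

*Proof.* For a prime $p\in[p_0,z]$, consider the $p$-ideals
$$
\big(p,(x-b)^3\big),\qquad\big(p^2,\,p(x-b),\,(x-b)^2\big),\qquad\big(p,(x-b)^2\psi^2\big). \tag{12}
$$
Here $1\le b<p$, and $\psi\ne x$ ranges over the monic irreducible polynomials in $\mathbb F_p[x]$ of degree at most $t$. These ideals have index $p^3$, $p^3$ and $p^{2+2\deg\psi}$, respectively. There are $\exp(O(\log^3n))$ of them, and the sum of their values of $\delta$ is at most
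$$
2p^{-2}+p^{-1}\sum_{d\ge1}p^{-d}\le4p^{-2}.
$$

Let $\mathcal B_p$ be the event that $p\mid a_0a_n$ or that $f$ lies in one of the ideals (12). By (1), $\mathbb P(p\mid a_0a_n)\le2H^2/p^2$. Apply Lemma 13 to each ideal in (12), and also to the unit ideal conditionally on $a_0,a_n$. This gives
$$
\sum_{p_0\le p\le z}\mathbb P(\mathcal A_p\cap\mathcal B_p)\ll\sum_p\frac{\log p}{p^2\log n}+\eta\exp(O(\log^3n))\ll\frac1{\log n}.
$$
Lemma 13 also gives $\mathbb P(\mathcal A_{p_0})\ll1/\log n$. We may therefore assume that $\mathcal A_{p_0}$ fails, that no event $\mathcal A_p\cap\mathcal B_p$ occurs, and that the conclusion of Lemma 12 holds.

Let $p$ be the largest prime in $(p_0,z]$ with $X_p\ge1$. Then $\mathcal A_p$ holds, so $\mathcal B_p$ fails. Choose $1\le b<p$ and $w\in\mathbb F_p[x]$ with
$$
f\equiv(x-b)^2w\pmod p.
$$
We have $p\nmid a_0a_n$. Avoiding the first ideal in (12) gives $w(b)\ne0$. Avoiding the second gives $p^2\nmid f(b)$, since $p\mid f'(b)$. Avoiding those of the third kind, together with Lemma 12 and $p\nmid a_0$, shows that $w$ is squarefree.

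By Hensel's lemma, $f=a_nUV$ with $U,V\in\mathbb Z_p[x]$ monic, $U\equiv(x-b)^2$ and $a_nV\equiv w\pmod p$. Since $p$ divides $f(b)$ exactly once, $U(x+b)$ is an Eisenstein quadratic. As $p$ is odd, $\operatorname{disc}U$ has valuation $1$. Both $\operatorname{disc}V$ and $\operatorname{Res}(U,V)$ are units. Hence
$$
\operatorname{disc}f=a_n^{2n-2}\operatorname{disc}U\cdot\operatorname{disc}V\cdot\operatorname{Res}(U,V)^2
$$
has valuation $1$.

Over the maximal unramified extension of $\mathbb Q_p$, the polynomial $V$ splits and $U$ remains irreducible. The Galois group of $f$ over that field is therefore generated by a transposition. It is a subgroup of the Galois group over $\mathbb Q$. ∎

**Proof of Theorem 1.** By Jordan's theorem, a primitive subgroup of $S_n$ that contains a transposition is $S_n$. The theorem follows from Propositions 11 and 14. ∎

## 7. Bounded coefficients: proof of Theorem 2

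Now $M(f)\le H\sqrt{n+1}$ almost surely. We use two results of Dobrowolski [Dob, Theorem 1 and Lemma 3]. Let $\alpha$ be an algebraic number of degree $d\le n$ that is neither zero nor a root of unity, and let $g$ be its minimal polynomial over $\mathbb Z$.

- For $d\geq3$ we have $\log M(g)\gg(\log\log d/\log d)^3$. For $d\le2$, the measure $M(g)$ is bounded away from $1$. Hence $\log M(g)\ge(\log n)^{-3}$ for large $n$.
- There are at most $\log_2d$ primes $q$ for which $\alpha^q$ has degree less than $d$.

We first recall Konyagin's argument [Kon] (see also [BV, BKK]) that these facts imply
$$
\mathbb P(f(\alpha)=0)\le\exp(-c_1n/\log^4n) \tag{13}
$$
for some $c_1=c_1(\rho)>0$. Choose a prime $q\in(\log^4n,2\log^4n]$ such that $\alpha^q$ has degree $d$. The minimal polynomial of $\alpha^q$ over $\mathbb Z$ then has measure $M(g)^q\ge n$. It cannot divide a nonzero integer polynomial of degree at most $n$ with coefficients bounded by $2H$, since such a polynomial has measure at most $2H\sqrt{n+1}<n$. So, given the other coefficients, at most one choice of $(a_{jq})_{0<jq<n}$ gives $f(\alpha)=0$. The probability is at most $\rho^{\lfloor(n-1)/q\rfloor}$, which proves (13).

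**Part (a).** Assume the conclusion of Lemma 6 with $D=\lceil n/\log^4n\rceil$. Inequality (7) is impossible, so $f$ has no divisor with degree in $[D,n-D]$. If all irreducible factors had degree less than $D$, some product of them would have degree in $[D,2D]\subseteq[D,n-D]$. Hence $f$ has an irreducible divisor $h$ of degree greater than $n-D$.

By Lemma 6, $M(h)>\varepsilon\sqrt{n/2}$. Every divisor of $f/h$ therefore has degree less than $D$ and measure at most $2H/\varepsilon$. By Theorem 3, there are $\exp(O(n/\log^5n))$ such polynomials. Since $f(0)\neq0$, a union bound using (13) shows that, with probability $1-O(\exp(-cn/\log^4n))$, all roots of $f/h$ are roots of unity. This proves (a).

**Part (b).** By (a), it suffices to show that, with probability $1-O(1/n)$, no cyclotomic polynomial $\Phi_q$ with $q\ge3$ divides $f$. Lemma 6 with $D=\log^2n$ handles those of degree $\varphi(q)\ge\log^2n$. The remaining ones have $q\le2\varphi(q)^2\le2\log^4n$.

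Fix such a $q$. The sums $s_i=\sum_{j\equiv i\bmod q}a_j$, for $0\le i<q$, are independent. The Kolmogorov–Rogozin inequality [Rog] says that a sum of $r$ independent integer random variables, each with largest atom at most $\rho$, has largest atom $O_\rho(r^{-1/2})$. So each $s_i$ has largest atom at most $C\sqrt{q/n}$, where $C=C(\rho)$.

Given $s_{\varphi(q)},\dots,s_{q-1}$, the condition $\Phi_q\mid f$ determines the other $s_i$. Thus
$$
\mathbb P(\Phi_q\mid f)\le\big(C\sqrt{q/n}\big)^{\varphi(q)}.
$$
The values $q=3,4,6$ contribute $O(1/n)$. All other $q\ge3$ have $\varphi(q)\ge4$, and together they contribute $O(n^{-2}\log^{12}n)$. This proves (b).

Finally, take uniform $\pm1$ coefficients. For even $n$, both $f(1)$ and $f(-1)$ are odd. For odd $n$, each vanishes with probability
$$
2^{-n-1}\binom{n+1}{(n+1)/2}=\sqrt{\frac2{\pi n}}+O(n^{-3/2}).
$$
They vanish together only if the even-indexed and the odd-indexed coefficients both sum to zero, which has probability $O(1/n)$. This gives the last assertion of Theorem 2. ∎

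## References

[Baz] N. Bazlov, *Squarefree polynomials with missing digits*, arXiv:2608.17892.

[BBK] G. Blachar, E. Breuillard, G. Kozma, *Galois groups of random polynomials of large degree*, arXiv:2609.40123.

[BG] L. Bary-Soroker, N. Goldgraber, *Full Galois groups of polynomials with slowly growing coefficients*, arXiv:2404.13559.

[BHKP] L. Bary-Soroker, D. Hokken, G. Kozma, B. Poonen, *Irreducibility of Littlewood polynomials of special degrees*, arXiv:2308.04878.

[BK] L. Bary-Soroker, G. Kozma, *Irreducible polynomials of bounded height*, Duke Math. J. 169 (2020).

[BKK] L. Bary-Soroker, D. Koukoulopoulos, G. Kozma, *Irreducibility of random polynomials: general measures*, Invent. Math. 233 (2023).

[BS] M. Š. Birman, M. Z. Solomjak, *Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$*, Math. USSR-Sb. 2 (1967).

[BV] E. Breuillard, P. P. Varjú, *Irreducibility of random polynomials of large degree*, Acta Math. 223 (2019).

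[Cou] J.-M. Couveignes, *Enumerating number fields*, Ann. of Math. 192 (2020).

[DK] A. Dubickas, S. V. Konyagin, *On the number of polynomials of bounded measure*, Acta Arith. 86 (1998).

[Dob] E. Dobrowolski, *On a question of Lehmer and the number of irreducible factors of a polynomial*, Acta Arith. 34 (1979).

[Dub] A. Dubickas, *Polynomials with integral Mahler measures*, New York J. Math. 30 (2024).

[Kog] C. Kogler, *The Odlyzko–Poonen conjecture on irreducibility of random polynomials*, arXiv:2609.26771.

[Kon] S. V. Konyagin, *On the number of irreducible polynomials with 0,1 coefficients*, Acta Arith. 88 (1999).

[Mah] K. Mahler, *An inequality for the discriminant of a polynomial*, Michigan Math. J. 11 (1964).

[MO] J. E. Mazo, A. M. Odlyzko, *Lattice points in high-dimensional spheres*, Monatsh. Math. 110 (1990).

[MY] M. Michelen, O. Yakir, *Law of large numbers for the discriminant of random polynomials*, arXiv preprint, June 2025.

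[OP] A. M. Odlyzko, B. Poonen, *Zeros of polynomials with 0,1 coefficients*, Enseign. Math. 39 (1993).

[Poo] B. Poonen, *Squarefree values of multivariable polynomials*, Duke Math. J. 118 (2003).

[Rog] B. A. Rogozin, *An estimate for concentration functions*, Theory Probab. Appl. 6 (1961).

[Sch] W. M. Schmidt, *Number fields of given degree and bounded discriminant*, Astérisque 228 (1995).
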